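\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RE{\mathbb R}
\def\F{\mathfrak F}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\ep{\epsilon}
\def\om{\omega}
\def\vp{\varphi}
\def\n{\mathsf n}
\def\e{\mathsf e}
\def\gin{g^{\rm in}}
\def\p{\par\noindent}

\begin{document}

\title{The Point Limit of the Maxwell--Lorentz System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $N$ rigid charges with radius of order $\ep$, coupled to their field by the full nonlinear Maxwell--Lorentz equations, we let $\ep\downarrow0$ at fixed charges, subtracting from the momentum of each particle the divergent momentum of its comoving field. We prove that the solutions converge, along subsequences, to solutions of the Maxwell equations with point sources coupled to the relativistic Lorentz--Dirac equations. The limiting initial field is any sum of boosted Coulomb fields and a finite energy field $Z$. No smallness is assumed, and convergence holds until two charges collide, hence for all times when $N=1$.\par
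If $Z\in H^s$ with $s>1/2$, the limit is unique and the whole family converges. For $N=1$ this gives a global flow which conserves the renormalized energy and momentum. For every $s<1/2$ uniqueness fails.
\end{abstract}

\maketitle

\section{Introduction}
Given a radial function $\vp\in C_c^\infty(\RE^3)$ with $\vp\ge0$ and $\int\vp=1$, put $\vp_\ep:=\ep^{-3}\vp(\cdot/\ep)$. We consider the Maxwell--Lorentz system, or Abraham model, for $N$ rigid charges $e_j\ne0$ with positions $q_j$ and velocities $v_j=\dot q_j$. In Heaviside units with $c=1$ it reads
\begin{equation}\label{ML}
\begin{aligned}
&\dot E=\operatorname{curl}B-\sum_je_jv_j\,\vp_\ep(\cdot-q_j)\,,\qquad \dot B=-\operatorname{curl}E\,,\\
&\operatorname{div}E=\sum_je_j\,\vp_\ep(\cdot-q_j)\,,\qquad\operatorname{div}B=0\,,\\
&\frac{d}{dt}P^\ep_j(v_j)=e_j\int dx\,\vp_\ep(x-q_j)\,(E+v_j\times B)\,,
\end{aligned}
\end{equation}
where $P_j^\ep$ is the bare momentum. A charge $e$ in uniform motion carries a field with momentum $\ep^{-1}e^2P_f(v)$, where (see \cite{A,S})
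\begin{equation}\label{Pf}
P_f(v):=\mathcal E\left(\frac{1+|v|^2}{2|v|^3}\,\log\frac{1+|v|}{1-|v|}-\frac1{|v|^2}\right)v
\end{equation}
and $\mathcal E:=\frac1{8\pi}\iint dx\,dy\,\vp(x)\vp(y)/|x-y|$. Mass renormalization is the choice
\begin{equation}\label{ren}
P^\ep_j(v):=m_j\gamma v-\ep^{-1}e_j^2P_f(v)\,,\qquad\gamma:=(1-|v|^2)^{-1/2}\,,
\end{equation}
which gives the dressed particle the mass $m_j\in\RE$. For small velocities this is the familiar bare mass $m_j-\frac43e_j^2\mathcal E/\ep$. The counterterm is not proportional to $\gamma v$ because a rigid cut-off is not Lorentz invariant.

Since the work of Lorentz, Abraham and Dirac \cite{D} one expects that, as $\ep\downarrow0$, each charge obeys the Lorentz--Dirac equation
\begin{equation}\label{LD}
\frac d{dt}(m\gamma v)=\frac{e^2}{6\pi}\left(\frac d{dt}\Big(\gamma\frac d{dt}(\gamma v)\Big)-\alpha^2v\right)+F\,.
\end{equation}
Here $\alpha^2:=\gamma^4|\dot v|^2+\gamma^6(v\cdot\dot v)^2$ is the squared proper acceleration, and $F$ is the Lorentz force due to the free field and to the retarded fields of the other charges. The usual argument expands the self-force along a prescribed smooth world line. This gives no information on the solutions of \eqref{ML}. The bare mass tends to $-\infty$, and one has to exclude instabilities whose rate diverges with $1/\ep$. The problem is discussed in \cite{S} and in \cite[Appendix A.2.2]{AK}.

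The limit has been controlled in the dipole approximation, where the coupling to the field is linearized, by Bambusi and Noja \cite{BN}, Bambusi \cite{B}, and Noja and Posilicano \cite{NP1,NP2}. With the aim of removing that approximation, Posilicano \cite{P} constructed the linear dynamics of a field whose singularity moves with a given constant velocity. He then proposed a nonlinear vector field on the manifold of finite energy perturbations of boosted Coulomb fields, and left open whether it generates a flow. Three questions arise:\p
1. Do the solutions of \eqref{ML}, \eqref{ren} converge, and is the limit governed by \eqref{LD}?\p
2. Does the limit dynamics exist on the whole of that manifold, and for how long?\p
3. Is it determined by its initial data?

We answer the first two questions in Theorem \ref{main}. Convergence holds, along subsequences, for arbitrary finite energy perturbations and arbitrary subluminal velocities, and only a collision can interrupt it. The answer to the third is affirmative if the perturbation is in $H^s$ with $s>1/2$, and negative in general if $s<1/2$. The limit system is that proposed in \cite{P} with one additional term in the boundary condition (Remark \ref{compare}).

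To our knowledge no convergence result was available beyond the dipole approximation. In the work of Kunze and Spohn \cite{KS} and of Gralla, Harte and Wald \cite{GHW} the charge vanishes with the radius, and radiation reaction is a small correction. Gittel, Kijowski and Zeidler \cite{GKZ} and Marino \cite{M} start from point charges and postulate renormalized conservation laws; \cite{GKZ} solves the resulting Cauchy problem for one charge and regular fields. Kiessling and Tahvildar-Zadeh \cite{KT} obtain a well-posed theory by changing the vacuum law. The singular light fronts produced by incompatible data are studied in \cite{DH}. We do not treat collisions, covariant cut-offs or the exponent $s=1/2$, and the limit retains the runaway solutions of \eqref{LD}.

The sections are organized as follows.\p
{\it -- Section 2.} We write \eqref{ML} in the plane wave representation of Lax and Phillips \cite{LP}. For each direction $\om$ the self-interaction becomes an exact linear convolution in the variable $t-\om\cdot q(t)$, and the divergent term cancels identically (Theorem \ref{reform}).\p
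{\it -- Section 3.} The resulting equations still make sense at $\ep=0$, where they are equivalent to \eqref{LD}. We prove the conservation laws, show that no charge reaches the speed of light before a collision, and prove uniqueness (Theorems \ref{speed} and \ref{unique}).\p
{\it -- Section 4.} We prove the limit theorem. The main point is a coercivity estimate for the renormalized self-interaction which is uniform in $\ep$ (Lemma \ref{coercive}). It uses $\vp\ge0$, and needs no condition on the zeros of the Fourier transform of $\vp$.\p
{\it -- Section 5.} Example 1 shows that a scalar bare mass cannot replace \eqref{ren}. Example 2 gives two different motions with the same data in $H^s$, $s<1/2$.\p
{\it -- Appendix.} We prove two lemmas on changes of variable.

\section{Rigid charges}
We drop the index $j$ in formulas which concern one charge. Integrals in $d\om$ are over the unit sphere $S^2$, and $\xi_\perp:=\xi-(\om\cdot\xi)\om$. For $|v|<1$ we put
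$$\rho:=1-\om\cdot v\,,\qquad w:=v_\perp/\rho\,,\qquad J:=D_vw\,,$$
so that
\begin{equation}\label{J}
\rho J\xi=\xi_\perp+(\om\cdot\xi)w\,,\qquad \rho J^Tg=g+(w\cdot g)\om\quad\text{if }g\perp\om\,.
\end{equation}
Along a world line $q(t)$ we put $a:=\dot v$ and $\theta(t,\om):=t-\om\cdot q(t)$. Thus $\partial_t\theta=\rho$ and $\partial_tw=Ja$. The first identity below is Li\'enard's formula.

\begin{lemma}\label{lienard}
With $\alpha^2=\gamma^4|a|^2+\gamma^6(v\cdot a)^2$,
$$\int d\om\,(1,\om)\,\frac{|Ja|^2}\rho=\frac{8\pi}3\,\alpha^2(1,v)\,,\qquad\int d\om\,J^TJ=\frac{8\pi}3\,\gamma\,D_v(\gamma v)\,.$$
\end{lemma}
\begin{proof}
Let $k=(1,\om)$, $u=\gamma(1,v)$ and $V=u/(k\cdot u)$, with Minkowski products of signature $(+,-,-,-)$. The proper time derivative $V'$ satisfies $k\cdot V'=0$, so $-V'\cdot V'=\gamma^2|Ja|^2$. Hence $\gamma$ times the first integrand is $-k\,(V'\cdot V')/(k\cdot u)$. This is homogeneous of degree $-2$ in $k$, so its integral is a four-vector. In the rest frame it equals $\frac{8\pi}3|a|^2(1,0)$, which proves the first identity. Contraction with $(1,v)$ gives $\int d\om\,|Ja|^2=\frac{8\pi}3\gamma^{-2}\alpha^2$, which is the second.
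\end{proof}

Let $\F$ be the Hilbert space of the $f\in L^2(S^2\times\RE;\RE^3)$ with $\om\cdot f(\om,\sigma)=0$. Primes and convolutions refer to $\sigma$. For smooth $f$ with compact support define
$$(U_tf)(x):=\frac1{\sqrt8\,\pi}\int d\om\,(f',\om\times f')(\om,t-\om\cdot x)\,.$$

\begin{lemma}\label{plane}
$U_t$ extends to a unitary map from $\F$ onto the divergence free pairs $(E,B)\in L^2(\RE^3;\RE^6)$, and $t\mapsto U_tf$ solves the free Maxwell equations. For $s\ge0$, $U_tf\in H^s$ if and only if $f\in L^2(S^2;H^s(\RE))$.
\end{lemma}
\begin{proof}
Let $\hat f(\om,\nu):=(2\pi)^{-1/2}\int d\sigma\,e^{i\nu\sigma}f(\om,\sigma)$ and $f_\pm:=\hat f(\pm\om,\pm\nu)$, $\nu>0$. The Fourier transform of $U_0f$ at the point $\nu\om$ is
$$\frac{-i}{\sqrt2\,\nu}\,\big(f_+-f_-\,,\ \om\times(f_++f_-)\big)\,.$$
This gives unitarity and the statement on $H^s$. Each plane wave in $U_tf$ solves the free equations.
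\end{proof}

Let $\lambda(\sigma)$ be the integral of $\vp$ over a plane at distance $|\sigma|$ from the origin, and let $\chi:=\vp*\vp$ and $h:=\lambda*\lambda$. Then $h$ is related to $\chi$ as $\lambda$ is to $\vp$, so
$$h(\sigma)=2\pi\int_{|\sigma|}^\infty dr\,r\chi(r)\,,\qquad h(0)=4\pi\mathcal E\,,\qquad\int h=1\,.$$
Since $\chi\ge0$, the function
$$\mu:=-h'\,1_{[0,\infty)}/h(0)$$
is a probability density. We put $h^+:=h\,1_{[0,\infty)}$ and fix $\ell$ with $\operatorname{supp}h\subset[-\ell,\ell]$. The subscript $\ep$ always denotes the rescaling which preserves the integral.

By the Radon inversion formula, $\vp_\ep(x)=-\frac1{8\pi^2}\int d\om\,\lambda_\ep''(\om\cdot x)$. It follows by differentiation that
\begin{equation}\label{sol}
S^\ep_{q,v}(x):=\frac e{8\pi^2}\int d\om\,\lambda_\ep'(\om\cdot(x-q))\,(w-\om\,,\ \om\times w)
\end{equation}
solves the field equations in \eqref{ML} for one charge moving with constant velocity $v$. (One uses $\rho w+(\om\cdot v)\om=v$, and the fact that $\lambda''$ is even.) This field is odd in $x-q$, and an integration by parts shows that it is $O(|x|^{-2})$. There is no nonzero free field in $L^2$ travelling with speed less than one. Hence $S^\ep_{q,v}=\vp_\ep*S^0_{q,v}$, where $S^0_{q,v}$ is the boosted Coulomb field. An elementary integration shows that \eqref{Pf} can be written as
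\begin{equation}\label{Pf2}
e^2P_f(v)=\kappa^2h(0)\int d\om\,\Big(w+\frac12|w|^2\om\Big)\,,\qquad\kappa:=\frac e{\sqrt8\,\pi}\,.
\end{equation}
By \eqref{J}, $e^2D_vP_f=\kappa^2h(0)\int d\om\,\rho J^TJ$.

By Lemma \ref{plane}, every finite energy field which satisfies the constraints in \eqref{ML} has a unique decomposition
\begin{equation}\label{dec}
(E,B)(t)=\sum_jS^\ep_{j,q_j(t),v_j(t)}+Z(t)\,,\qquad Z(t)=U_tf_t\,,\quad f_t\in\F\,.
\end{equation}
Given a world line on $[0,T]$ and $b\in L^2(0,T;\RE^3)$, define $\psi[b]\in\F$ by
$$\psi[b](\om,\theta(t,\om)):=Jb(t)/\rho\,,\qquad0\le t\le T\,,$$
and $\psi[b]:=0$ elsewhere. If $|v|\le\bar v<1$, Lemma \ref{lienard} gives
\begin{equation}\label{norm}
\frac{8\pi}3\,\|b\|^2_{L^2}\le\|\psi[b]\|^2\le C_{\bar v}\,\|b\|_{L^2}^2\,.
\end{equation}
We then define
\begin{equation}\label{ft}
f_t^j:=f_0+\kappa_j\,\lambda_\ep*\psi_j[a_j1_{[0,t]}]\,,
\end{equation}
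and, for each charge,
\begin{equation}\label{g}
\begin{aligned}
&g:=\gin+\kappa K_\ep a\,,\qquad\gin(t,\om):=(\lambda_\ep*f_0)(\om,\theta(t,\om))\,,\\
&K_\ep b\,(t,\om):=(h_\ep^+*\psi[b])(\om,\theta(t,\om))\,.
\end{aligned}
\end{equation}
Note that $g_j(t,\om)=(\lambda_\ep*f_t^j)(\om,\theta_j(t,\om))$.

Finally we continue each world line to $t<0$ with constant velocity, and denote by $(E_k,B_k)$ its Li\'enard--Wiechert field \cite[Chapter 14]{Ja}:
\begin{equation}\label{LW}
E_k=\frac{e_k}{4\pi(1-\n\cdot v_k)^3}\left(\frac{\n-v_k}{\gamma_k^2R^2}+\frac{\n\times((\n-v_k)\times a_k)}R\right),\quad B_k=\n\times E_k\,.
\end{equation}
Here $v_k$ and $a_k$ are taken at the retarded time $s$, defined by $t-s=|x-q_k(s)|=:R$, and $\n:=(x-q_k(s))/R$. The formula extends to world lines of class $H^2$ by approximation. Along a curve $x=x(t)$,
\begin{equation}\label{ret}
R\ge\frac12\,|x-q_k(t)|\,,\qquad\dot s=\frac{1-\n\cdot\dot x}{1-\n\cdot v_k(s)}\,.
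\end{equation}
We put
\begin{equation}\label{G}
G_j(t):=e_j\sum_{k\ne j}\int dy\,\chi_\ep(y)\,(E_k+v_j(t)\times B_k)(t,q_j(t)+y)\,.
\end{equation}

\begin{theorem}\label{reform}
The system \eqref{ML}, \eqref{ren} is equivalent to $f_t=f_0+\sum_j(f_t^j-f_0)$ together with the equations
\begin{equation}\label{newton}
\frac d{dt}(m\gamma v)=\kappa\int d\om\,\rho J^T\partial_tg+G\,,
\end{equation}
one for each charge. Equivalently,
\begin{equation}\label{sys}
p=m\gamma v-\kappa\int d\om\,\rho J^Tg\,,\qquad\dot p=G-\kappa\int d\om\,(Ja\cdot g)\,\om\,,
\end{equation}
where the first equality defines $p$. Given $\bar v<1$ and $\ep$ small enough, the Cauchy problem with finite energy data and $|v_j(0)|\le\bar v$ has a unique solution, which can be continued as long as all $|v_j|\le\bar v$.
\end{theorem}
\begin{proof}
By \eqref{dec} the field equations reduce to $U_t\dot f_t=-\sum_jD_vS_j^\ep\,a_j$. By \eqref{sol} this means
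\begin{equation}\label{fdot}
\dot f_t(\om,\sigma)=\sum_j\kappa_j\,\lambda_\ep(\sigma-\theta_j(t,\om))\,J_ja_j\,,
\end{equation}
which integrates to the stated formula. The field $S_k^\ep+U_t(f_t^k-f_0)$ has only the $k$-th charge as a source and equals $S_k^\ep$ at $t=0$. It is therefore $\vp_\ep*(E_k,B_k)$, and the fields with $k\ne j$ exert the force $G_j$ on the $j$-th charge. The rest of the field is $S_j^\ep+U_tf_t^j$, and $S_j^\ep$ exerts no force because it is odd.

For $\xi\perp\om$ one has $\xi+v\times(\om\times\xi)=\rho^2J^T\xi$. Thus the force exerted by $U_tf_t^j$ is
$$\kappa\int d\om\,\rho^2J^T(\lambda_\ep*f_t^j)'(\om,\theta(t,\om))=\kappa\int d\om\,\rho J^T\Big(\partial_tg-\frac{\kappa h(0)}\ep\,Ja\Big)\,.$$
By \eqref{Pf2} the last term contributes $-\ep^{-1}e^2\frac d{dt}P_f(v)$, and this cancels the counterterm in \eqref{ren}. We obtain \eqref{newton}, which is equivalent to \eqref{sys} by \eqref{J}.

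By \eqref{Pf2} and Lemma \ref{lienard}, $D_vP_j^\ep$ is negative definite for $|v|\le\bar v$ and small $\ep$. So the last line of \eqref{ML} can be solved for $a_j$. Together with \eqref{fdot} it gives an ordinary differential equation for $(q_j,v_j,f)$. Its right hand side is Lipschitz on bounded sets and grows at most linearly in $\|f\|$.
\end{proof}

\section{Point charges}
Formulas \eqref{dec}--\eqref{G} and \eqref{sys} make sense at $\ep=0$ if we put $\lambda_0:=\delta$, $\chi_0:=\delta$ and $h_0^+:=\delta/2$. Then
$$\gin=f_0(\om,\theta(t,\om))\,,\qquad g=\gin+\frac{\kappa\,Ja}{2\rho}\,.$$
Since $\partial_t\theta=\rho>0$, $\gin$ belongs to $L^2((0,T)\times S^2)$ for every $f_0\in\F$. The first equation in \eqref{sys} now determines $a$, and $p$ becomes an independent variable. The phase space is therefore
$$\M:=\big\{X=((q_j,v_j,p_j)_{j\le N},f_0)\ :\ |v_j|<1,\ q_j\ne q_k\text{ for }j\ne k,\ f_0\in\F\big\}\,,$$
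with the topology of $\RE^{9N}\times\F$.

A {\it solution of the point system} on $[0,T]$ with datum $X$ consists of functions $q_j\in H^2(0,T)$ and $p_j\in W^{1,1}(0,T)$ which take the prescribed initial values, satisfy $|v_j|<1$ and $q_j\ne q_k$ on $[0,T]$, and solve \eqref{sys} with $\ep=0$ almost everywhere. Its field is given by \eqref{dec} with $f_t=f_0+\sum_j(f_t^j-f_0)$. By convolving with $\vp_\ep$ and using the previous proof, one sees that this field is $U_tf_0+\sum_k(E_k,B_k)$. So it solves the Maxwell equations with point sources.

With $\tau:=e^2/6\pi$, Lemma \ref{lienard} turns \eqref{sys} into
\begin{equation}\label{point}
\begin{aligned}
p&=m\gamma v-\tau\gamma\frac d{dt}(\gamma v)-\kappa\int d\om\,\rho J^T\gin\,,\\
\dot p&=G-\tau\alpha^2v-\kappa\int d\om\,(Ja\cdot\gin)\,\om\,.
\end{aligned}
\end{equation}
Eliminating $p$, we get the Lorentz--Dirac equation \eqref{LD}, in the sense of distributions, with $F=G+F^{\rm in}$ and
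$$F^{\rm in}:=\kappa\,\frac d{dt}\int d\om\,\rho J^T\gin-\kappa\int d\om\,(Ja\cdot\gin)\,\om\,.$$
For smooth $f_0$ one has $F^{\rm in}=\kappa\int d\om\,\rho^2J^Tf_0'(\om,\theta)$, which is the Lorentz force of the free field $U_tf_0$. For general $f_0$, $F^{\rm in}$ is the extension of that force by continuity. Thus the point system is the Maxwell--Lorentz--Dirac system. When $f_0$ is smooth, prescribing $p(0)$ amounts to prescribing the initial acceleration.

For $\ep\ge0$ and for each charge define
$$P:=p+\frac12\int d\om\,\om\,\|f_t^j(\om,\cdot)\|^2\,,\qquad H:=\frac m\gamma+v\cdot p+\frac12\,\|f_t^j\|^2\,.$$

\begin{lemma}\label{cons}
For $\ep\ge0$, any solution of \eqref{sys} satisfies $\dot P=G$ and $\dot H=v\cdot G$. Moreover
\begin{equation}\label{fb}
\int d\om\,\rho(t,\om)\,\|f_t^j(\om,\cdot)\|^2\le C\,(1+\|G\|_{L^1(0,t)})\,,
\end{equation}
where $C$ depends only on $m$ and on bounds for $|p(0)|$ and $\|f_0\|$. If $|v(t)|\le\bar v$, the same bound holds for $|p(t)|$, with $C$ depending also on $\bar v$.
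\end{lemma}
\begin{proof}
One has $\frac12\partial_t\|f_t^j(\om,\cdot)\|^2=\kappa\,Ja\cdot g$. For $\ep>0$ this follows by differentiating \eqref{ft}. For $\ep=0$ the left hand side is $\frac\rho2(|\gin+\kappa Ja/\rho|^2-|\gin|^2)$, which is the same. Hence $\dot P=G$. By \eqref{sys},
$$\frac d{dt}\Big(\frac m\gamma+v\cdot p\Big)=a\cdot(p-m\gamma v)+v\cdot\dot p=v\cdot G-\kappa\int d\om\,Ja\cdot g\,,$$
so $\dot H=v\cdot G$. The left hand side of \eqref{fb} equals $2(H-v\cdot P-m/\gamma)$. Finally $|p|\le|P|+\frac12\|f_t^j\|^2$.
\end{proof}

The combination $H-v\cdot P$ is familiar from the stability theory of solitons with positive bare mass \cite{S}. Here it controls the field although the bare mass is negative.

\begin{remark}\label{compare}
Let $N=1$ and $\ep>0$. The field $S^\ep$ is the sum of an electrostatic field and of $U_t(-\kappa\lambda_\ep(\cdot-\theta)w)$. From this and Lemma \ref{plane} one finds that $P$ is the total momentum $P^\ep(v)+\int dx\,E\times B$. With $Z=(Z_E,Z_B)$ we can write
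$$P=m\gamma v-\kappa\int d\om\,g-\kappa\int d\om\,(w\cdot g)\,\om+\int dx\,Z_E\times Z_B\,.$$
The second term is $e$ times the smeared vector potential of $Z$. The first, second and fourth terms correspond to those in the boundary condition proposed in \cite[Section 5]{P}. The third, which is absent there, is the momentum due to the interference of $Z$ with the transverse comoving field. Our results concern the system which includes this term.
\end{remark}

\begin{theorem}\label{speed}
Consider a solution of the point system on $[0,T)$, $T<\infty$, such that $|q_j-q_k|\ge d>0$ for $j\ne k$. Then $\sup_{t<T}|v_j(t)|<1$ for all $j$.
\end{theorem}
\begin{proof}
We first show that $G_j\in L^2(0,T)$. By \eqref{ret} the retarded times are at most $T-d/2$. Up to that time $|v_k|$ stays away from one and $a_k\in L^2$. So the first term in \eqref{LW} is bounded. The second term, say $E'$, is orthogonal to $\n$ and exerts the force
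$$e_j\big((1-\n\cdot v_j)E'+(v_j\cdot E')\,\n\big)\,.$$
Since $|v_j\cdot E'|^2\le2(1-\n\cdot v_j)|E'|^2$, the square of this force is at most $C\dot s\,|a_k(s)|^2$. This is integrable.

Now \eqref{fb} bounds $\int d\om\,\rho(t,\om)\|(f_t^j-f_0)(\om,\cdot)\|^2$ uniformly in $t<T$. By \eqref{ft} and Lemma \ref{lienard} this means
$$\int_0^tds\,\alpha(s)^2\,(1-v(t)\cdot v(s))\le C\,.$$
But $1-v(t)\cdot v(s)\ge\frac12\gamma(s)^{-2}$ and $\dot\gamma^2\le\alpha^2$. Thus $\dot\gamma/\gamma\in L^2(0,T)$, and $\log\gamma$ is bounded.
\end{proof}

For $1\le r<2$ let $V^r(I)$ be the Banach algebra of functions of bounded $r$-variation on an interval $I$, with norm
$$\|u\|_{V^r(I)}:=\sup_I|u|+\sup_{t_0<\dots<t_n}\Big(\sum_i|u(t_i)-u(t_{i-1})|^r\Big)^{1/r}.$$
This norm is invariant under increasing changes of variable. Let $\D$ be the set of the $f\in\F$ such that, for some $r<2$ and some representative of $f$,\p
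H3.1)
$$\int d\om\,\|f(\om,\cdot)\|_{V^r(I)}<\infty\quad\text{for every bounded interval }I\,.$$
For $1/2<s<1$ the space $H^s(\RE)$ embeds in $V^{1/s}(I)$ \cite{FV}. By Lemma \ref{plane}, $f_0\in\D$ whenever $Z(0)\in H^s$ with $s>1/2$. Unlike $H^s$, the class $\D$ allows the jumps which \eqref{ft} creates.

\begin{theorem}\label{unique}
If $f_0\in\D$, the point system has at most one solution on any interval $[0,T]$ with given datum. Moreover $f_t\in\D$ for all $t$.
\end{theorem}
\begin{proof}
Solve the first equation in \eqref{point} for $a$. Since $v$ and $p$ are absolutely continuous and $\theta$ is increasing in $t$, H3.1 gives $a\in V^r([0,T])$. Hence $f_t\in\D$ by \eqref{ft}, and $v$ is Lipschitz.

Suppose that two solutions agree on $[0,t_0]$, and distinguish the second by a tilde. Let $I=[t_0,t_0+\delta]$ and
$$A:=\max_j\,\sup\Big\{\Big|\int_Idt\,(a_j-\tilde a_j)\cdot\xi\Big|\ :\ \|\xi\|_{V^r(I)}\le1\Big\}<\infty\,.$$
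The constants below do not depend on $\delta$. Testing with indicator functions gives $|v-\tilde v|\le CA$ on $I$. Thus $\|\partial_t\theta-\partial_t\tilde\theta\|_{L^1(I)}\le C\delta A$. By Lemma \ref{young} and H3.1,
\begin{equation}\label{d1}
\Big|\int d\om\int_Idt\,(\gin-\tilde g^{\rm in})\cdot\xi(t,\om)\Big|\le C\delta A\,\sup_\om\|\xi(\cdot,\om)\|_{V^r(I)}\,.
\end{equation}

If $\delta$ is small, \eqref{ret} shows that all the retarded times $s,\tilde s$ in $G_j,\tilde G_j$ are at most $t_0$. They therefore refer to the same world lines. By their definition and \eqref{ret}, $|s-\tilde s|\le C|q_j-\tilde q_j|$ and $|\dot s-\dot{\tilde s}|\le CA$, and $\dot s$, $\dot{\tilde s}$ are Lipschitz. Now $G_j$ is affine in the $a_k(s)$, with coefficients which are smooth functions of $q_j-q_k(s)$, $v_j$ and $v_k(s)$. Applying Lemma \ref{young} to $u=a_k$ we get
\begin{equation}\label{d2}
\Big|\int_{t_0}^tdt'\,(G_j-\tilde G_j)\Big|\le C\delta A\,,\qquad t\in I\,.
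\end{equation}

Subtract the second equations in \eqref{point} for the two solutions. Apart from $G-\tilde G$, each term is of one of three kinds: it is bounded pointwise by $C\sup_I|v-\tilde v|$; or it is $a-\tilde a$ times a function bounded in $V^r(I)$; or it is as in \eqref{d1}. With \eqref{d2} this gives $\sup_I|p-\tilde p|\le CA$. Now solve the first equations for $a$ and $\tilde a$, subtract, and test against $\xi$. By \eqref{d1},
$$A\le C\delta\,\max_j\,\sup_I\big(|v_j-\tilde v_j|+|p_j-\tilde p_j|\big)+C\delta A\le C\delta A\,.$$
So $A=0$ for small $\delta$, and the solutions agree beyond $t_0$.
\end{proof}

\section{The point limit}
As an equation for $a$, the first equation in \eqref{sys} is a Volterra equation of the first kind, and it gives no control on high frequencies. We therefore add to it $\ep$ times \eqref{newton}. With
$$L_\ep b:=\int d\om\,\rho J^T(1+\ep\partial_t)K_\ep b$$
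the result is
\begin{equation}\label{key}
\kappa^2L_\ep a=m\gamma v-p-\kappa\int d\om\,\rho J^T(1+\ep\partial_t)\gin+\ep\,\frac d{dt}(m\gamma v)-\ep\,G\,.
\end{equation}
Since $\ep\,(h_\ep^+)'=h(0)(\delta-\mu_\ep)$, we have, with $\psi=\psi[b]$,
\begin{equation}\label{dK}
\begin{aligned}
\ep\,\partial_tK_\ep b&=h(0)\,\rho\,(\psi-\mu_\ep*\psi)(\om,\theta(t,\om))\,,\\
\ep\,\partial_t\gin&=\rho\,(\ep\lambda_\ep'*f_0)(\om,\theta(t,\om))\,.
\end{aligned}
\end{equation}
Thus, if $|v|\le\bar v$, the $L^2((0,T)\times S^2)$ norms of $K_\ep b$ and $\ep\partial_tK_\ep b$ are at most $C_{\bar v}\|b\|_{L^2}$. Those of $\gin$ and $\ep\partial_t\gin$ are at most $C_{\bar v}\|f_0\|$.

\begin{lemma}\label{coercive}
For every $\bar v<1$ there are $c,\eta>0$ with the following property. Let $\ep,T>0$ and $q\in C^1([0,T])$, with $|v|\le\bar v$ and
\begin{equation}\label{osc}
|v(t)-v(t')|\le\eta\quad\text{whenever}\quad|t-t'|\le\ell\ep/(1-\bar v)\,.
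\end{equation}
Then $\int_0^Tdt\,b\cdot L_\ep b\ge c\,\|b\|^2_{L^2}$ for all $b\in L^2(0,T;\RE^3)$.
\end{lemma}
\begin{proof}
For each $\om$ use $\sigma=\theta(t,\om)$ as the variable. Regard $\rho$ as a function of $\sigma$, extended to $\RE$ by constants. Since $d\sigma=\rho\,dt$ and $Jb=\rho\psi$,
$$\int_0^Tdt\,b\cdot L_\ep b=\int d\om\,d\sigma\,\Big(\rho\,\psi\cdot h_\ep^+*\psi+h(0)\rho^2\,\psi\cdot(\psi-\mu_\ep*\psi)\Big)\,.$$
The kernels are supported in $[0,\ell\ep]$ and have integrals $1/2$ and $1$. By \eqref{osc}, $\rho$ varies by at most $\eta$ on intervals of length $\ell\ep$. Put $\Psi:=\sqrt\rho\,\psi$. Up to an error bounded by $C\eta\|\Psi\|^2$, the right hand side is then
$$\int d\om\,d\sigma\,\Big(\Psi\cdot h_\ep^+*\Psi+h(0)\rho\,\Psi\cdot(\Psi-\mu_\ep*\Psi)\Big)\,.$$
The first term equals $\frac12\|\lambda_\ep*\Psi\|^2$, because $h=\lambda*\lambda$ and $\lambda$ is even. In the second, with $\Psi_y:=\Psi(\om,\sigma-y)$, write
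$$2\,\Psi\cdot(\Psi-\Psi_y)=|\Psi-\Psi_y|^2+|\Psi|^2-|\Psi_y|^2\,.$$
For $0\le y\le\ell\ep$ the integral of $\rho\,(|\Psi|^2-|\Psi_y|^2)$ is at most $\eta\|\Psi\|^2$ in modulus. Since $\mu\ge0$ and $\rho\ge1-\bar v$, Plancherel's theorem yields
$$\int_0^Tdt\,b\cdot L_\ep b\ge\int d\om\,d\nu\,\Sigma(\ep\nu)\,|\hat\Psi(\om,\nu)|^2-C\eta\,\|\Psi\|^2\,,$$
where
$$\Sigma(\nu):=\frac12\,\Big|\int dy\,\lambda(y)e^{i\nu y}\Big|^2+(1-\bar v)\,h(0)\int dy\,\mu(y)(1-\cos\nu y)\,.$$
The function $\Sigma$ is continuous and $\Sigma(0)=1/2$. Its second term is strictly positive for $\nu\ne0$ and tends to $(1-\bar v)h(0)$ at infinity. Hence $\inf\Sigma>0$. Choose $\eta$ small and use \eqref{norm}.
\end{proof}

\begin{lemma}\label{consist}
Let $\ep_n\downarrow0$. Let $q^n\to q$ in $C^1([0,T])$ with $|v^n|\le\bar v$, $b_n\to b$ in $L^2$, and $f_0^n\to f_0$ in $\F$. Define all operators with index $n$ by means of $q^n$. Then $\psi^n[b_n]\to\psi[b]$ in $\F$, and in $L^2((0,T)\times S^2)$
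$$K_{\ep_n}b_n\to\frac{Jb}{2\rho}\,,\quad g^{{\rm in},n}\to f_0(\om,\theta)\,,\quad\ep_n\partial_tK_{\ep_n}b_n\to0\,,\quad\ep_n\partial_tg^{{\rm in},n}\to0\,.$$
In particular $L_{\ep_n}b_n\to L_0b:=\frac12\int d\om\,J^TJb$ in $L^2(0,T)$.
\end{lemma}
\begin{proof}
The first statement is clear if $b_n=b$ is continuous with compact support in $(0,T)$. It follows in general from \eqref{norm}. Convolution with $h_\ep^+$, $\lambda_\ep$, $\mu_\ep$ and $\ep\lambda_\ep'$ converges strongly on $\F$ to $\frac12$, $1$, $1$ and $0$ respectively. Now use \eqref{g}, \eqref{dK} and Lemma \ref{comp}.
\end{proof}

\begin{lemma}\label{mutual}
Suppose that $|v_j|\le\bar v$ and $|q_j-q_k|\ge d$ on $[0,T]$. For small $\ep$, for $t\le T$ and $i=1,2$,
$$\|G_j\|_{L^i(0,t)}\le C\Big(1+\sum_k\|a_k\|_{L^i(0,t)}\Big)\,,$$
where $C$ depends only on $\bar v$, $d$, $T$ and the charges. If $\ep_n\downarrow0$ and world lines obeying these bounds converge in $H^2(0,T)$, then $G_j^n$ converges in $L^2(0,T)$ to the force $G_j$ of the limit world lines at $\ep=0$.
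\end{lemma}
\begin{proof}
In \eqref{G} we have $|y|\le d/2$ for small $\ep$. By \eqref{ret}, $R\ge d/4$ and $\dot s\ge(1-\bar v)/2$. The bound follows from \eqref{LW} by changing variable from $t$ to $s$.

For the convergence take any sequence $y_n\to0$. The retarded times along $q_j^n+y_n$ converge uniformly, and so do the coefficients in \eqref{LW}. By Lemma \ref{comp}, $a_k^n(s^n)\to a_k(s)$ in $L^2$. Hence the integrand in \eqref{G} converges in $L^2(0,T)$, uniformly for $y\in\operatorname{supp}\chi_{\ep_n}$.
\end{proof}

Finite energy initial data for \eqref{ML} determine $f_0$ by \eqref{dec}, and they determine
$$p_j(0)=m_j\gamma_jv_j-\kappa_j\int d\om\,\rho_jJ_j^T(\lambda_\ep*f_0)(\om,-\om\cdot q_j)\,.$$
If the positions are distinct, they thus define a point of $\M$. We consider sequences of data such that\p
H4.1) $\ep_n\downarrow0$, {\it and the corresponding points $X_n$ converge to $X$ in $\M$.}\p
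By Remark \ref{compare}, for $N=1$ this says that the position, the velocity, the field $Z(0)$ and the total momentum converge. Every datum is reached in this way:

\begin{lemma}\label{attain}
For every $X\in\M$ and every $\ep_n\downarrow0$ there are data satisfying {\rm H4.1}.
\end{lemma}
\begin{proof}
Keep $q_j$ and $v_j$, and put
$$f_0^\ep:=f_0+\ep\sum_k\lambda_\ep(\sigma+\om\cdot q_k)\,J_k\xi_k\,.$$
Prescribing the $p_j(0)$ gives a linear system for the vectors $\xi_k$, with blocks
$$\kappa_j\,\ep\int d\om\,h_\ep(\om\cdot(q_k-q_j))\,\rho_jJ_j^TJ_k\,.$$
The diagonal blocks are invertible and independent of $\ep$, and the others are $O(\ep)$. The right hand side is $o(\ep^{-1/2})$. Indeed $\|\lambda_\ep\|_{L^2}=C\ep^{-1/2}$, and only the values of $f_0$ on a set of measure $O(\ep)$ enter. Thus $\|f_0^\ep-f_0\|\le C\ep^{1/2}\sum_k|\xi_k|\to0$.
\end{proof}

We can now prove the main result.

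\begin{theorem}\label{main}
Suppose that {\rm H4.1} holds, and let $(q_j^n,p_j^n,Z^n)$ be the corresponding solutions of \eqref{ML}, \eqref{ren}.\p
1. There are a subsequence, a time $T_*\in(0,\infty]$ and a solution of the point system on $[0,T_*)$ with datum $X$, with the following property. For every $T<T_*$ the $n$-th solution exists on $[0,T]$ for large $n$, and
$$q_j^n\to q_j\ \text{in }H^2(0,T)\,,\quad p_j^n\to p_j\ \text{in }W^{1,1}(0,T)\,,$$
$$\sup_{0\le t\le T}\|Z^n(t)-Z(t)\|_{L^2(\RE^3)}\to0\,.$$
2. Either $T_*=\infty$, or $\min_{j\ne k}|q_j(t)-q_k(t)|\to0$ as $t\uparrow T_*$. In particular $T_*=\infty$ if $N=1$.\p
3. If $f_0\in\D$, for instance if $Z(0)\in H^s$ with $s>1/2$, then the limit solution depends only on $X$, and not on $\vp$ or on the approximating data. In this case the whole sequence converges.
\end{theorem}
\begin{proof}
For an integer $i$ consider the conditions
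\begin{equation}\label{region}
|v_j|\le1-1/i\,,\qquad|q_j-q_k|\ge1/i\quad(j\ne k)\,.
\end{equation}
We take $i$ so large that $X$ satisfies them strictly. Let $T_n^i$ be the largest time, at most $i$, up to which the $n$-th solution exists and satisfies \eqref{region}. For large $n$ this is well defined by Theorem \ref{reform}. If $T_n^i<i$, equality holds at time $T_n^i$ in one of the conditions.

{\it Step 1: a uniform bound.} Fix $i$, and put $A_n(t):=\sum_j\|a_j^n\|^2_{L^2(0,t)}$ for $t\le T_n^i$. The constants below may depend on $i$ but not on $n$. Lemmas \ref{cons} and \ref{mutual} give
$$|p_j^n(t)|^2+\|G_j^n\|^2_{L^2(0,t)}\le C\,(1+A_n(t))\,.$$
Suppose that all the world lines satisfy \eqref{osc} on $[0,t]$. Then \eqref{key} and Lemma \ref{coercive} give, for $t'\le t$,
$$A_n(t')\le C+C\int_0^{t'}A_n+C\ep_n^2A_n(t')\,.$$
For large $n$, Gronwall's lemma yields $A_n(t)\le K$, with $K$ independent of $n$ and $t$.

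Conversely, $A_n(t)\le K+1$ implies $|v_j^n(t')-v_j^n(t'')|^2\le(K+1)|t'-t''|$ on $[0,t]$. This implies \eqref{osc} once $n$ is large, independently of $t$. Since $A_n$ is continuous and $A_n(0)=0$, we conclude that
\begin{equation}\label{apriori}
A_n(T_n^i)\le K
\end{equation}
for large $n$, and that \eqref{osc} holds on $[0,T_n^i]$.

{\it Step 2: convergence.} Pass to a subsequence along which $T_n^i\to T^i$ for every $i$. By \eqref{apriori}, $T^i>0$. The $T^i$ are nondecreasing, and we put $T_*:=\lim_iT^i$. Fix $T<T_*$.

By \eqref{apriori}, $q_j^n$ is bounded in $H^2(0,T)$ and $g_j^n$ is bounded in $L^2$. By \eqref{sys}, $p_j^n$ is then bounded in $W^{1,1}(0,T)$. Along a further subsequence, $q_j^n\to q_j$ in $C^1$ and $p_j^n\to p_j$ in $L^2$. By Lemma \ref{consist} the right hand side of \eqref{key} converges in $L^2(0,T)$ to
$$Y:=m\gamma v-p-\kappa\int d\om\,\rho J^Tf_0(\om,\theta)\,.$$
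The matrix $L_0$ is invertible by Lemma \ref{lienard}. Put $b:=\kappa^{-2}L_0^{-1}Y$. Lemma \ref{consist} gives $L_{\ep_n}(a^n-b)\to0$, so $a^n\to b$ strongly in $L^2$ by Lemma \ref{coercive}. Therefore $b=a$, $q^n\to q$ in $H^2$, and the first equation in \eqref{sys} holds at $\ep=0$.

Lemmas \ref{consist} and \ref{mutual} now give $g^n\to g$ and $G^n\to G$ in $L^2$. Thus the right hand side of the second equation in \eqref{sys} converges in $L^1$. Since $p^n(0)$ converges by H4.1, $p^n\to p$ in $W^{1,1}$, and the limit solves the point system with datum $X$.

If $t_n\to t$ in $[0,T]$, then $a^n1_{[0,t_n]}\to a1_{[0,t]}$ in $L^2$. By \eqref{ft} and Lemma \ref{consist}, $f^n_{t_n}\to f_t$ in $\F$. Since $t\mapsto f_t$ is continuous and $U_t$ is unitary, $Z^n\to Z$ uniformly on $[0,T]$. A diagonal argument in $T$ proves 1.

{\it Step 3: continuation.} Suppose that $T_*<\infty$ and that the minimal distance does not tend to zero. The positions are Lipschitz, so the distances are bounded below on $[0,T_*)$. By Theorem \ref{speed} the limit satisfies \eqref{region} on $[0,T_*)$ for some $i>T_*$.

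Since $T^{2i}\le T_*<2i$, for large $n$ the $n$-th solution attains equality at time $T_n^{2i}$ in \eqref{region} with index $2i$. At any fixed $t<T^{2i}$ it converges to the limit solution, which satisfies \eqref{region} with index $i$. By \eqref{apriori}, its positions and velocities change by at most $C(T_n^{2i}-t)^{1/2}$ between the two times. For $t$ close to $T^{2i}$ this is a contradiction, which proves 2.

{\it Step 4.} If $f_0\in\D$, then by Theorem \ref{unique} and by 2 any two limit solutions coincide and have the same $T_*$. Every subsequence has a further subsequence converging to this solution, and 3 follows.
\end{proof}

By Lemma \ref{attain} the theorem also gives the existence of solutions of the point system for every $X\in\M$. For one charge we obtain the following

\begin{corollary}
Let $N=1$. The point system has a global solution for every datum in $\M$, and it conserves $H$ and $P$. On the dense set of data with $f_0\in\D$, the maps
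$$(q,v,p,Z)(0)\mapsto(q,v,p,Z)(t)$$
extend to a one-parameter group of homeomorphisms, which is the limit of the renormalized Maxwell--Lorentz dynamics.
\end{corollary}
\begin{proof}
Conservation is Lemma \ref{cons} with $G=0$. For $\sigma>\theta(t,\om)$ one has $f_t=f_0$. Hence a solution restarted at time $t$, with the field profile $f_t(\om,\sigma+t)$, is again a solution. By Theorem \ref{unique} the maps form a semigroup.

Given a solution on $[0,T]$, replace $q(t)$, $p(t)$ and $f_0(\om,\sigma)$ by $q(T-t)$, $-p(T-t)$ and $-f_T(-\om,T-\sigma)$. Then $g(t,\om)$ becomes $-g(T-t,-\om)$, and \eqref{sys} is preserved. This time reversal provides the inverse maps.

Finally let $X_n\to X$ within the given set, and fix $T$. By Theorem \ref{main} we can choose $\ep_n<1/n$ and a solution of \eqref{ML} which stays within $1/n$ of the point solution with datum $X_n$ on $[0,T]$. These solutions satisfy H4.1, so they converge to the point solution with datum $X$. This proves continuity.
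\end{proof}

\section{Examples}
\p{\it -- Example 1.} Let $N=1$, and replace \eqref{ren} by $P^\ep(v)=M_\ep\gamma v$, with arbitrary real $M_\ep$. Consider solutions on $[0,T]$ such that $|v^\ep|\le\bar v$, $a^\ep$ is bounded in $L^2$ and $f_0^\ep$ is bounded in $\F$. We claim that any uniform limit $v$ of the $v^\ep$ has constant modulus.

The proof of Theorem \ref{reform} gives \eqref{sys} with $m\gamma v$ replaced by $M_\ep\gamma v+\ep^{-1}e^2P_f(v)$. This function of $t$ therefore differs from a constant by a function which is bounded in $L^2(0,T)$. Divide by $|M_\ep|+\ep^{-1}$ and pass to a subsequence. We find that $c_1\gamma v+c_2P_f(v)$ is constant, for some $(c_1,c_2)\ne(0,0)$. Its squared modulus is an analytic function of $|v|$ which vanishes at zero. By \eqref{Pf} it is unbounded as $|v|\uparrow1$. So its level sets are discrete, and $|v|$ is constant.

Thus, under these bounds, no scalar bare mass gives a limit in which a rigid charge changes its speed.

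\vskip10pt\p
{\it -- Example 2.} Let $N=1$ and $s<1/2$. We construct $Z(0)\in H^s$ for which the point system has two solutions with $q(0)=v(0)=p(0)=0$. The field exerts no force on a charge at rest at the origin, while its radiation pressure drives a second motion.

Fix a unit vector $\e$ and put $z:=\om\cdot\e$. We look for a motion $q=x\e$, and write $v$, $a$, $p$ for the components along $\e$. Take
$$f_0(\om,\sigma)=\frac{\partial_z\Phi(z,\sigma)}{2\pi\kappa\,(1-z^2)}\ \e_\perp\,,$$
with $\Phi$ vanishing near $z=\pm1$. Here $\rho=1-vz$ and $J\e=\e_\perp/\rho^2$. By axial symmetry \eqref{point} reduces to
\begin{equation}\label{line}
\tau\gamma^4a=m\gamma v-p-I_1\,,\qquad\dot p=-\tau\gamma^6a^2v-aI_2\,,
\end{equation}
where
$$(I_1,I_2):=\int_{-1}^1dz\,\Big(\frac1\rho\,,\,\frac z{\rho^2}\Big)(\partial_z\Phi)(z,t-zx)\,.$$
If $x=v=0$ then $I_1=0$. So $x=v=p=0$ is a solution for every such $\Phi$.

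For the second solution fix $\beta\in C_c^\infty(-1,1)$ with $\int\beta=1$ and $\int z\beta=-1$. Fix an integer $k\ge1$ and put
$$l:=2k+3\,,\qquad\zeta(t):=t^{k+l+1}\sin(t^{-l})\,.$$
We shall arrange that $x>0$ for small $t>0$, and that
\begin{equation}\label{Phi}
\Phi(z,t-zx(t))=\xi(t)\beta(z)\,,\qquad\xi:=\zeta/x\,.
\end{equation}
Then
\begin{equation}\label{dPhi}
(\partial_z\Phi)(z,t-zx)=\xi\beta'+(\dot\zeta-v\xi)\,\beta/\rho\,,
\end{equation}
and an integration by parts gives
\begin{equation}\label{I}
I_1=\beta_1(v)\,(\dot\zeta-2v\xi)\,,\qquad I_2=\beta_2(v)\,\dot\zeta+\beta_3(v)\,\xi\,.
\end{equation}
The $\beta_i$ are smooth, with $\beta_1(0)=1$ and $\beta_2(0)=-1$.

Put $c_0:=l/(2\tau^2(l-1)(l-2))$. Consider the ordinary differential equations \eqref{line}, \eqref{I} for $(x,v,p)$, with $\xi$ replaced by $\zeta/\max(x,c_0t^l/2)$. Then $\xi=O(t^{k+1})$, and
$$\dot\zeta=-l\,t^k\cos(t^{-l})+O(t^{k+l})\,.$$
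The right hand sides are continuous up to $t=0$, so Peano's theorem gives a local solution with zero data. By Gronwall's lemma $v,p=O(t^{k+1})$ and $a=O(t^k)$. Hence
$$\tau a=-\dot\zeta-p+O(|v|)\,,\qquad\dot p=-\dot\zeta^2/\tau+O(t^{2k+1})\,.$$
The second relation gives
$$p=-\frac{l^2\,t^{l-2}}{2\tau(l-2)}+O(t^{l-1})\,.$$
Integrate the first relation and use $\zeta=O(t^l)$ and Gronwall's lemma. We get $v=l\,c_0t^{l-1}+O(t^l)$, and so
$$x=c_0t^l+O(t^{l+1})\,.$$
Thus the replacement of $\xi$ has no effect on some interval $(0,2t_1]$.

Now define $\Phi$ by \eqref{Phi} for $0<t<2t_1$, with $\xi$ multiplied by a smooth cut-off which equals one on $[0,t_1]$ and vanishes near $2t_1$. Put $\Phi:=0$ elsewhere. Then $(x,p)$ is a nonzero solution of the point system on $[0,t_1]$.

It remains to check the regularity of $f_0$. The right hand side of \eqref{dPhi} is $O(t^k)$, and its $t$-derivative is $O(t^{k-l-1})$, uniformly in $z$. It is therefore H\"older continuous in $t$ with exponent $k/(l+1)=k/(2k+4)$. The same holds for $f_0$ as a function of $\sigma$, and $f_0$ has compact support. By Lemma \ref{plane}, $Z(0)\in H^s$ as soon as $s<k/(2k+4)$, which is true for large $k$.

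\section{Appendix: Changes of variable}

\begin{lemma}\label{comp}
Let $\Theta_n,\Theta\in C^1([0,T])$ have derivatives at least $c>0$, and let $\Theta_n\to\Theta$ uniformly. If $u_n\to u$ in $L^2(\RE)$, then $u_n\circ\Theta_n\to u\circ\Theta$ in $L^2(0,T)$. The same is true in $L^2((0,T)\times S^2)$ if $u_n\to u$ in $L^2(S^2\times\RE)$ and $\Theta_n,\Theta$ depend continuously on $\om$, the other hypotheses being uniform in $\om$.
\end{lemma}
\begin{proof}
The maps $u\mapsto u\circ\Theta_n$ and $u\mapsto u\circ\Theta$ have norm at most $c^{-1/2}$. So it suffices to consider $u_n=u$ continuous with compact support, and then the convergence is uniform.
\end{proof}

We use Young's inequality \cite{Y} in the following form: if $1\le r<2$, $\xi\in V^r(I)$ and $u\in C^1(I)$, then
$$\Big|\int_Idt\,\xi\,\dot u\Big|\le C_r\,\|\xi\|_{V^r(I)}\|u\|_{V^r(I)}\,.$$

\begin{lemma}\label{young}
Let $I$ be a compact interval. Let $\Theta_0,\Theta_1\in C^1(I)$ take values in a compact interval $I'$, agree at the left end point of $I$, and have Lipschitz derivatives which are at least $c>0$. Then, for $1\le r<2$,
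$$\Big|\int_Idt\,(u\circ\Theta_1-u\circ\Theta_0)\,\xi\Big|\le C\,\|u\|_{V^r(I')}\,\|\xi\|_{V^r(I)}\,\|\dot\Theta_1-\dot\Theta_0\|_{L^1(I)}\,,$$
where $C$ depends only on $r$, $c$ and bounds for the total variations of $\dot\Theta_0$ and $\dot\Theta_1$.
\end{lemma}
\begin{proof}
Extend $u$ by constants and mollify it. This does not increase its $V^r$ norm, and the mollified functions converge boundedly almost everywhere. So we may assume that $u$ is smooth. With $\Theta_y:=(1-y)\Theta_0+y\Theta_1$ the integral equals
$$\int_0^1dy\int_Idt\ \frac{\xi\,(\Theta_1-\Theta_0)}{\dot\Theta_y}\ \frac d{dt}(u\circ\Theta_y)\,.$$
Now $\|u\circ\Theta_y\|_{V^r(I)}\le\|u\|_{V^r(I')}$ and $\|\Theta_1-\Theta_0\|_{V^r(I)}\le2\|\dot\Theta_1-\dot\Theta_0\|_{L^1(I)}$, while $1/\dot\Theta_y$ is bounded in $V^1(I)$. Young's inequality concludes the proof.
\end{proof}

\end{document}
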